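\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}{Remark}

\begin{document}

\title[Topological generation and Nielsen equivalence]{Topological generation of compact Lie groups \\ and Nielsen equivalence}
\author{Claude}
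\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group and let $r \geqs 3$. The automorphism group of the free group of rank $r$ acts on $G^r$ by Nielsen transformations, and we determine all of its orbit closures and all of its ergodic invariant probability measures. In particular, if $G$ is connected then every topologically generating $r$-tuple has a dense orbit. If $G$ is also semisimple, then the tuple can be transformed so that two of its entries already generate. This proves Gelander's compact analogue of Wiegold's conjecture. Such results were known when $r$ is large in terms of $G$, and they are false for $r=2$. We give applications to Zariski dense subgroups of algebraic groups and to the homology of finite covers of graphs.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Let $G$ be a compact Lie group and let $r \geqs 2$ be an integer. Given $x = (x_1, \ldots, x_r) \in G^r$, write $G(x)$ for the closure of $\la x_1, \ldots, x_r \ra$ and set
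\[
\Delta = \{x \in G^r \,:\, G(x) = G\}.
\]
We call the elements of $\Delta$ \emph{generating tuples}. Since $G$ is a real algebraic group whose closed subgroups are algebraic, $G(x)$ is also the Zariski closure of $\la x_1, \ldots, x_r\ra$.

The analogous set for a simple algebraic group is studied by Burness, Gerhardt and Guralnick in \cite{BGG}. They show that, as $x$ runs over an irreducible subvariety of $G^r$, the group $G(x)$ either always lies in a proper parabolic subgroup or is generically constant up to conjugacy. They then determine when various products of conjugacy classes meet $\Delta$. One of their sources of subvarieties is the application of word maps to a given family of tuples. In this paper we start from a single tuple and ask which tuples can be reached from it by invertible word maps.

To make this precise, let $F$ be the free group of rank $r$ and identify $G^r$ with $\Hom(F,G)$. Then $\Aut(F)$ acts on $G^r$, and the action is generated by the \emph{Nielsen transformations}, which permute the entries, invert an entry, or multiply one entry by another. The orbit $\N(x)$ of $x$ is its \emph{Nielsen class}.

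For a finite simple group, a conjecture attributed to Wiegold asserts that the generating $r$-tuples form a single Nielsen class whenever $r \geqs 3$. The difficulty is to show that every class contains a \emph{redundant} tuple, one from which an entry can be deleted without losing generation. We refer to \cite{Lu} for a survey. The conjecture is known for a few families (see \cite{Gil}, for example), and for groups of Lie type when $r$ is large in terms of the rank \cite{AG}.

For a connected compact Lie group and $r \geqs 3$, the action of $\Aut(F)$ on $G^r$ is ergodic. This was proved by Goldman \cite{Go} for ${\rm SU}(2)$ and by Gelander \cite{Ge1} in general, and it implies that almost every Nielsen class is dense. In \cite{Ge2}, Gelander formulated analogues of Wiegold's conjecture for Lie groups. For a connected compact simple group they predict that \emph{every} generating tuple with $r \geqs 3$ is Nielsen equivalent to a redundant one, and that every such tuple has a dense class. Recently, Cohen and Vigdorovich \cite{CV} obtained redundancy when $r$ is large in terms of the rank of $G$, and Cantat, Dupont and Martin-Baillon \cite{CDM} described the orbit closures and invariant measures when $r$ is large in terms of $G$. As far as we know, these are the strongest general results to date. Our aim is to remove the dependence of $r$ on $G$.

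There are two visible constraints on $\N(x)$. The subgroup $H = G(x)$ is constant on $\N(x)$. In addition, if $\bar{y}$ denotes the image of $y \in H^r$ in the finite set $(H/H^0)^r$, then $\bar{y}$ stays in a single Nielsen class. So $\N(x)$ is contained in
\begin{equation}\label{e:Omega}
\Omega(x) = \{ y \in H^r \,:\, \bar{y} \in \N(\bar{x})\},
\end{equation}
which is a union of connected components of $H^r$. Our main result states that there are no further constraints on its closure.

\begin{theorem}\label{t:main1}
Let $G$ be a compact Lie group, let $r \geqs 3$ and let $x \in G^r$. Then the closure of $\N(x)$ is $\Omega(x)$.
\end{theorem}

The connected case gives the compact analogue of Wiegold's conjecture.

\begin{corol}\label{c:wiegold}
Let $G$ be a connected compact Lie group, let $r \geqs 3$ and let $x \in \Delta$.
\begin{itemize}
\item[{\rm (i)}] $\N(x)$ is dense in $G^r$. In other words, $\Aut(F)$ acts minimally on $\Delta$.
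\item[{\rm (ii)}] If $G$ is semisimple, then there exists $y \in \N(x)$ such that $\la y_1, y_2 \ra$ is dense in $G$.
\end{itemize}
\end{corol}

\begin{remk}\label{r:1}
We make three observations on these statements.
\begin{itemize}
\item[{\rm (a)}] The condition $r \geqs 3$ is necessary. If $r=2$, then the conjugacy class of $[x_1,x_2]$ is constant on $\N(x)$, up to inversion.
\item[{\rm (b)}] Part (ii) of the corollary fails for tori. If $\alpha$ is irrational, then the columns of $\alpha I_3$ generate $(\mathbb{R}/\mathbb{Z})^3$, but no proper subtuple of a Nielsen equivalent triple does.
\item[{\rm (c)}] Theorem \ref{t:main1} says nothing about Nielsen classes in the finite group $H/H^0$. In particular, we do not prove Wiegold's conjecture for finite simple groups.
\end{itemize}
\end{remk}

Our second result is the corresponding classification of invariant measures.

\begin{theorem}\label{t:main2}
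Let $G$ be a compact Lie group and let $r \geqs 3$. Then the ergodic $\Aut(F)$-invariant Borel probability measures on $G^r$ are precisely the normalized Haar measures on the sets $\Omega(x)$.
\end{theorem}

In \cite{CDM,CV}, a long tuple is used to free up a spare entry. When $r=3$ no such entry need be available, and we argue differently. If we fix all but one entry of a tuple, then the remaining entry can be multiplied by any element of the closed subgroup generated by the others without leaving the orbit closure. This is the basic move of \cite{Go,Ge1}. We compare its effect on two different subtuples at a generic point of the orbit closure, where genericity is modelled on \cite[Theorem 2]{BGG}. An orthogonality argument then shows that these moves span the tangent space of $H^r$.

This argument gives no information if every proper subtuple generates a finite group, throughout the Nielsen class. That possibility is excluded by the following result of Burnside type.

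\begin{theorem}\label{t:main3}
Let $r \geqs 3$ and let $x$ be a homomorphism from $F$ to a compact Lie group. If every proper free factor of $F$ has finite image under $x$, then $x(F)$ is finite.
\end{theorem}

\begin{remk}\label{r:2}
Theorem \ref{t:main3} may be viewed as a non-abelian counterpart of a theorem of Boggi, Putman and Salter \cite{BPS}, which states that the rational homology of a finite cover of a surface is spanned by lifts of loops lying in three-holed spheres. Like theirs, our proof uses Hodge theory. We first apply the maximum principle to a volume defined by Hodge norms, in the spirit of Griffiths' proof of the theorem of the fixed part. We then use a theorem of Lasell and Ramachandran \cite{LR} from the study of the Shafarevich conjecture. For linear groups in which only the primitive elements are assumed to have finite order, see \cite{MP}.
\end{remk}

We now give two applications. The first concerns Zariski dense subgroups.

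\begin{corol}\label{c:alg}
Let $\mathbf{G}$ be a connected semisimple algebraic group over a number field $K$ such that $\mathbf{G}(K_v)$ is compact for some real place $v$. Let $r \geqs 3$ and suppose that the entries of $x \in \mathbf{G}(K)^r$ generate a Zariski dense subgroup.
\begin{itemize}
\item[{\rm (i)}] $\N(x)$ is Zariski dense in $\mathbf{G}^r$, and it contains a tuple $y$ such that $\la y_1,y_2\ra$ is Zariski dense in $\mathbf{G}$.
\item[{\rm (ii)}] Suppose that $K = \Q$ and $\mathbf{G}$ is simply connected and absolutely almost simple. Then for all but finitely many primes $p$, the reduction of $x$ is Nielsen equivalent to a redundant generating tuple of $\mathbf{G}(\mathbb{F}_p)$, via an automorphism of $F$ that does not depend on $p$.
\end{itemize}
\end{corol}

Our proofs rely on a positive definite invariant form, and we do not know whether (i) holds without the hypothesis on $v$.

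The second application concerns the linear representations of finite index subgroups of $\Aut(F)$ introduced by Grunewald and Lubotzky \cite{GL}. They proved that these have large arithmetic image when the underlying presentation of a finite group is redundant. For arbitrary presentations, Farb and Hensel \cite{FH} proved that no nonzero vector has a finite orbit. We obtain irreducibility for every presentation.

\begin{corol}\label{c:hom}
Let $r \geqs 3$, let $\pi : F \to Q$ be a surjection onto a finite group and let $W$ be an irreducible $\Q Q$-module. Then every finite index subgroup of $\{\varphi \in \Aut(F) \,:\, \pi\varphi = \pi\}$ acts irreducibly on the rational vector space $H^1(F,W)$.
\end{corol}

The paper is organized as follows. Section \ref{s:prel} fixes notation and introduces generic points. We prove Theorem \ref{t:main3} in Section \ref{s:finite}, which is the only place where Hodge theory appears. Theorem \ref{t:main1} is proved in Section \ref{s:main} and Theorem \ref{t:main2} in Section \ref{s:meas}. The corollaries are deduced in Section \ref{s:cor}.

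\section{Preliminaries}\label{s:prel}

For the rest of the paper, $r \geqs 3$ and $H$ is a compact Lie group with Lie algebra $V$. We fix an $H$-invariant inner product on $V$, which gives a bi-invariant Riemannian metric on $H$. Set $X = \Hom(F,H) = H^r$. A point of $X$ is \emph{generating} if its image is dense in $H$, and a subset of $X$ is \emph{invariant} if it is stable under $\Aut(F)$. An \emph{$H$-module} is a finite dimensional real representation. There are only countably many of these up to isomorphism.

\subsection{Closed subgroups}

The following facts are standard (see \cite{Bre,Pa}).

\begin{lem}\label{l:palais}
\mbox{ }
\begin{itemize}
\item[{\rm (i)}] $H$ has only countably many conjugacy classes of closed subgroups.
\item[{\rm (ii)}] Every closed subgroup of $H$ is the stabilizer of a vector in some $H$-module.
\item[{\rm (iii)}] If a vector $v$ in an $H$-module has stabilizer $L$, then the stabilizer of every vector sufficiently close to $v$ is conjugate to a subgroup of $L$.
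\end{itemize}
\end{lem}

In particular, if $L < L'$ are distinct closed subgroups, then $\dim M^L > \dim M^{L'}$ for some $H$-module $M$.

If a group $B$ acts orthogonally on a space $W$, we write $[B,W]$ for the span of the vectors $(b-1)w$. Here it suffices to let $b$ run over a generating set. There is an orthogonal decomposition $W = W^B \oplus [B,W]$.

\begin{lem}\label{l:closed}
Let $L_\alpha$ be a family of closed subgroups of $H$, with Lie algebras $\mathfrak{l}_\alpha$. Then the subgroup $N$ generated by the groups $[L_\alpha,L_\alpha^0]$ is closed and connected, and its Lie algebra is generated by the spaces $[L_\alpha,\mathfrak{l}_\alpha]$.
\end{lem}

\begin{proof}
Each $[L_\alpha,L_\alpha^0]$ is the product of the semisimple part of $L_\alpha^0$ and finitely many subtori of its center. So it is closed and connected, with Lie algebra $[L_\alpha,\mathfrak{l}_\alpha]$. Hence $N$ is a connected Lie subgroup with the stated Lie algebra. It contains the commutator subgroup of its closure $\bar{N}$, and its image in the torus $\bar{N}/[\bar{N},\bar{N}]$ is generated by subtori and is therefore closed. Thus $N = \bar{N}$.
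\end{proof}

\begin{lem}\label{l:schur}
A group whose center has finite index, and which is generated by finitely many elements of finite order, is finite.
\end{lem}

\begin{proof}
The commutator subgroup is finite by Schur's theorem, and the abelianization is finite by hypothesis.
\end{proof}

\begin{lem}\label{l:codim}
Let $\mathcal{C}$ be a component of $X$ that contains a generating point. Then the non-generating points of $\mathcal{C}$ lie in a countable union of smooth images of manifolds of dimension at most $\dim X-2$.
\end{lem}

\begin{proof}
Every point of $\mathcal{C}$ maps $F$ onto $H/H^0$. So a non-generating point of $\mathcal{C}$ has its image in a closed subgroup $L$ with $\dim L<\dim H$. The points with image in a conjugate of $L$ form the image of $H \times_L L^r$, which has dimension
\[
\dim X - (r-1)(\dim H - \dim L) \leqs \dim X - 2.
\]
Now apply Lemma \ref{l:palais}(i).
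\end{proof}

\subsection{Cocycles}

Let $x \in X$. We let $F$ act on $V$ through ${\rm Ad} \circ x$. If $x_s$ is a smooth curve in $X$ with $x_0=x$, then its \emph{velocity} is the map
\[
z(w) = \frac{d}{ds}\Big|_{s=0} x_s(w)x(w)^{-1} \qquad (w \in F).
\]
It satisfies $z(ww') = z(w)+wz(w')$, and this identifies the tangent space of $X$ at $x$ with the space of cocycles $Z^1(F,V)$.

For a subgroup $B \leqs F$, let $H_B(x)$ be the closure of $x(B)$ and let $\h_B(x)$ be its Lie algebra. Given a basis $a_1, \ldots, a_r$ of $F$, set
\[
B_j = \la a_i \,:\, i \ne j \ra.
\]
For $u \in V$, let $u\partial_j$ be the cocycle taking the value $u$ on $a_j$ and vanishing on $B_j$. This notation depends on the choice of basis.

\begin{lem}\label{l:move}
Let $Y \subseteq X$ be closed and invariant, let $x \in Y$ and let $h \in H_{B_j}(x)$. Then the homomorphism that agrees with $x$ on $B_j$ and sends $a_j$ to $hx(a_j)$ belongs to $Y$. In particular, if $u \in \h_{B_j}(x)$ then $u\partial_j$ is the velocity of a smooth curve in $Y$.
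\end{lem}

\begin{proof}
If $h=x(w)$ with $w \in B_j$, apply the automorphism of $F$ that fixes $B_j$ and sends $a_j$ to $wa_j$. The general case follows since $Y$ is closed. For the final claim, take $h=\exp(su)$.
\end{proof}

\subsection{Generic points}

Let $Y$ be a nonempty closed subset of $X$. For a finitely generated subgroup $B \leqs F$, a closed subgroup $L \leqs H$ and an $H$-module $M$, set
\[
Y(B,L) = \{y \in Y \,:\, \mbox{$H_B(y)$ is conjugate to $L$}\}, \qquad d_{M,B}(y) = \dim M^{y(B)}.
\]
Each function $d_{M,B}$ is upper semicontinuous on $X$.

\begin{defn}\label{d:generic}
A point $x \in Y$ is \emph{generic in $Y$} if, for every finitely generated $B \leqs F$, the closure of $Y(B,H_B(x))$ contains a neighborhood of $x$ in $Y$.
\end{defn}

A point that is not generic lies in the boundary, relative to $Y$, of the closure of some $Y(B,L)$. By Lemma \ref{l:palais}(i) there are only countably many such boundaries, and each is nowhere dense in $Y$. So generic points exist by the Baire category theorem.

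\begin{lem}\label{l:rigid}
Let $x$ be generic in $Y$ and let $B \leqs F$ be finitely generated.
\begin{itemize}
\item[{\rm (i)}] Each function $d_{M,B}$ is constant on a neighborhood of $x$ in $Y$.
\item[{\rm (ii)}] Let $z$ be the velocity at $x$ of a smooth curve in $Y$, and let $v \mapsto \bar{v}$ be the orthogonal projection from $V$ to $P=\h_B(x)^\perp$. Then there exists $q \in P$ such that
\[
\overline{z(w)} = (w-1)q \quad \mbox{for all $w \in B$.}
\]
\item[{\rm (iii)}] If $Y$ is the closure of the Nielsen class of a generating point, then $x$ is generating.
\end{itemize}
\end{lem}

\begin{proof}
Set $L = H_B(x)$. By semicontinuity, $d_{M,B} \leqs \dim M^L$ near $x$, and the reverse inequality holds on the closure of $Y(B,L)$. This gives (i).

For (ii), choose an $H$-module $M$ and a vector $v \in M$ with stabilizer $L$. Let $x_s$ be the given curve. The space $M^{x_s(B)}$ is the kernel of a linear map that depends smoothly on $s$, and by (i) this map has constant rank for small $s$. So there is a smooth curve $v_s \in M^{x_s(B)}$ with $v_0=v$. Differentiating the equation $x_s(w)v_s=v_s$ gives
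\[
z(w) \cdot v = (1-x(w))\dot{v}_0 \quad \mbox{for all $w \in B$.}
\]
The map $\xi \mapsto \xi \cdot v$ from $V$ to $M$ is $L$-equivariant with kernel $\h_B(x)$, so it embeds $P$ in $M$. We obtain $q$ by projecting $-\dot{v}_0$ equivariantly onto the image of $P$.

In the setting of (iii), the generating points are dense in $Y$. So (i) gives $d_{M,F}(x) = \dim M^H$ for every $M$, and thus $H_F(x)=H$ by Lemma \ref{l:palais}(ii).
\end{proof}

\section{Proof of Theorem \ref{t:main3}}\label{s:finite}

In this section $x \in X$ is a generating point such that $x(B)$ is finite for every proper free factor $B$ of $F$. We must show that $H$ is finite. We first prove that $\N(x)$ is finite up to conjugacy, and we then extend $x$ to the fundamental group of a projective surface.

\subsection{Punctured spheres}\label{ss:spheres}

Fix distinct points $p_1, \ldots, p_r \in \PP^1(\mathbb{C})$ and let $C$ be their complement. Set
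\[
S = \{(t,w) \in C \times C \,:\, t \ne w\}.
\]
The first projection $S \to C$ is a fibration with fibers $\Sigma_t = C \setminus \{t\}$, and we obtain an exact sequence
\[
1 \to F \to \pi_1(S) \to \pi_1(C) \to 1.
\]
Let $\tilde{C}$ be the universal cover of $C$. A point $\tau \in \tilde{C}$ lying over $t$ determines an identification of $\pi_1(\Sigma_t)$ with $F$, up to inner automorphisms. A deck transformation changes this identification by an automorphism of $F$.

A simple loop $g$ separating $\{t,p_i\}$ from the other punctures cuts $\Sigma_t$ into two pieces, and gives a decomposition
\begin{equation}\label{e:amalgam}
F = B' *_{\la g \ra} B''.
\end{equation}
Here $B'$ and $B''$ are free factors of ranks $2$ and $r-1$. \emph{Both are proper, since $r \geqs 3$.} Note also that the loop around any one puncture lies in a proper free factor.

Let $W$ be a finite dimensional real orthogonal $F$-module, viewed as a local system on $\Sigma_t$. Let $E \subseteq H^1(F,W)$ be the image of the compactly supported cohomology of $\Sigma_t$. This subspace does not depend on $\tau$. By \cite{Zu}, each class in $E$ has a unique square-integrable harmonic representative, and the cup product and the Hodge star make $E$ into a polarized real Hodge structure of weight one. Let $\| \cdot \|_\tau$ be the $L^2$-norm of the harmonic representative. We use the same notation for the induced norms on exterior powers of $E$.

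\begin{lem}\label{l:hodge}
\mbox{ }
\begin{itemize}
\item[{\rm (i)}] If $\alpha$ is a compactly supported closed $W$-valued $1$-form on $\Sigma_t$, then $\|[\alpha]\|_\tau \leqs \|\alpha\|_{L^2}$.
\item[{\rm (ii)}] If $\xi \in \bigwedge^d E$, then $\tau \mapsto \|\xi\|_\tau$ is a continuous subharmonic function on $\tilde{C}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta$ be the harmonic representative of $[\alpha]$. The cup product depends only on cohomology classes, so
\[
\|\beta\|_{L^2}^2 = \int \beta \wedge *\beta = \int \alpha \wedge *\beta \leqs \|\alpha\|_{L^2}\|\beta\|_{L^2}.
\]
This gives (i).

Now consider (ii). The $(1,0)$-part of $E \otimes \mathbb{C}$ is the space of square-integrable holomorphic forms. These are the global sections of $\Omega^1_{\PP^1} \otimes \mathcal{W}_\tau$, where $\mathcal{W}_\tau$ is the Deligne extension of $W \otimes \mathbb{C}$ with local exponents in $(-1,0]$. This space has constant dimension $\frac{1}{2}\dim E$, so it varies holomorphically with $\tau$ by Grauert's theorem. We therefore have a holomorphic period map from $\tilde{C}$ to the Siegel space of $E$.

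Along a geodesic in the Siegel space, the norm of $\xi$ has the form $(\sum_k c_ke^{\lambda_k s})^{1/2}$ with $c_k \geqs 0$, which is a convex function of $s$. A smooth geodesically convex function on a K\"ahler manifold is plurisubharmonic, and (ii) follows.
\end{proof}

\subsection{Finiteness of the orbit}

\begin{prop}\label{p:finiteorbit}
The set $\N(x)$ is contained in finitely many orbits of $H$ acting on $X$ by conjugation.
\end{prop}

\begin{proof}
By Selberg's lemma, $x(F)$ has a torsion-free subgroup of finite index $e$, so its finite subgroups have order at most $e$. For a proper free factor $B$, let $B(e)$ be the intersection of the normal subgroups of $B$ of index at most $e$. Then $B(e)$ has finite index in $B$. Define
\[
Z = \{ y \in X \,:\, \mbox{$y(B(e))=1$ for every proper free factor $B$}\}.
\]
This is an invariant real algebraic subset of $X$. It contains $x$ and it is stable under conjugation.

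Let $X^*$ be the open set of points of $X$ whose centralizer is the center $Z(H)$, and put $Z^* = Z \cap X^*$. Then $\N(x) \subseteq Z^*$. The quotient $X^*/H$ is a semialgebraic manifold whose tangent space at the class of $y$ is $H^1(F,V)$, where $F$ acts through $y$. Let $d$ be the dimension of the semialgebraic set $Z^*/H$. It suffices to show that $d=0$, so suppose that $d>0$.

Let $R$ be the set of points near which $Z^*/H$ is a $C^1$ submanifold of dimension $d$. It is nonempty and stable under $\Aut(F)$.

\medskip

\noindent \emph{Step 1. A bound for tangent vectors.}

\medskip

Let $z$ be the velocity of a $C^1$ curve in $Z$, and write $|z|$ for its length in the Riemannian manifold $X$. Fix a decomposition \eqref{e:amalgam}. The cocycle $z$ vanishes on $B'(e)$ and $B''(e)$, so its restrictions to $B'$ and $B''$ are cocycles of finite groups. By averaging, these restrictions are the coboundaries of vectors $v', v'' \in V$ with
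\[
|v'|,\, |v''| \leqs c|z|.
\]
Here $c$ depends on $e$ and on the decomposition, but not on the point of $Z$. The vector $v'-v''$ is fixed by $g$, so it defines a flat section over any annulus in $\Sigma_t$ with core $g$. By the Mayer--Vietoris sequence, the class of $z$ is represented up to sign by $d\phi \otimes (v'-v'')$, where $\phi$ is a function that equals $0$ on one side of the annulus and $1$ on the other. In particular, $[z] \in E$.

If the annulus is conformally equivalent to $\{1<|w|<e^m\}$, then we can choose $\phi$ with Dirichlet integral arbitrarily close to $2\pi/m$. So Lemma \ref{l:hodge}(i) gives
\begin{equation}\label{e:neck}
\|[z]\|_\tau \leqs \epsilon(\tau)|z|, \qquad \epsilon(\tau) = 2c\sqrt{2\pi/m}.
\end{equation}
Using a fixed annulus for nearby values of $\tau$, we see that $\epsilon$ can be taken to be locally bounded on $\tilde{C}$.

Now let $t \to p_i$ in a slit disc about $p_i$, and lift this slit disc to $\tilde{C}$. Then we can use a single decomposition \eqref{e:amalgam} and the annuli
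\[
\{w \,:\, 2|t-p_i|<|w-p_i|<\rho\},
\]
where $\rho$ is small and fixed. Here $m \to \infty$, so $\epsilon(\tau) \to 0$.

\medskip

\noindent \emph{Step 2. A subharmonic volume.}

\medskip

By Step 1, every tangent space of $R$ lies in the corresponding space $E$. So $\|\cdot\|_\tau$ defines a Riemannian metric on $R$. It is continuous on $R$, since the conjugacy classes of the local monodromies are locally constant there. Let $\vol(\tau)>0$ be the volume of $R$ in this metric.

Choose a semialgebraic set of representatives in $Z^*$ for $Z^*/H$. This is a bounded semialgebraic set of dimension $d$, so it has finite $d$-dimensional volume $\kappa$ in $X$. Then \eqref{e:neck} gives
\begin{equation}\label{e:vol}
\vol(\tau) \leqs \kappa\,\epsilon(\tau)^d.
\end{equation}
In local coordinates on $R$, the volume density at a given point is $\|\xi\|_\tau$ for a fixed $\xi \in \bigwedge^dE$. By Lemma \ref{l:hodge}(ii) and dominated convergence, $\vol$ is a continuous subharmonic function on $\tilde{C}$.

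Let $\gamma$ be a deck transformation. The corresponding automorphism of $F$ preserves $R$ and carries the metric at $\tau$ to the metric at $\gamma\tau$. So $\vol$ descends to a subharmonic function on $C$. By \eqref{e:vol} it tends to $0$ at each of $p_1, \ldots, p_r$. The maximum principle now gives $\vol=0$, which is a contradiction.
\end{proof}

\subsection{A fibered surface}

We will use the following theorem of Lasell and Ramachandran \cite[Theorem 4.1]{LR}. It also follows from the existence of the Shafarevich morphism of a semisimple representation; see \cite[Theorem A]{DY}.

\begin{thm}\label{t:LR}
Let $T$ be a smooth complex projective variety, let $D \subseteq T$ be a connected projective curve and let $\sigma$ be a semisimple complex representation of $\pi_1(T)$. Suppose that $\sigma$ is trivial on the image of the fundamental group of the normalization of each irreducible component of $D$. Then the image of $\pi_1(D)$ under $\sigma$ is finite.
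\end{thm}

\begin{proof}[Proof of Theorem \ref{t:main3}]
The group $\pi_1(S)$ acts on $F$ by conjugation. Let $\Pi$ be the subgroup fixing the $H$-conjugacy class of $x$. It contains $F$, and it has finite index by Proposition \ref{p:finiteorbit}. Since $x$ is generating, for each $\gamma \in \Pi$ there is a unique element $\sigma(\gamma) \in H/Z(H)$ such that
\[
x(\gamma w\gamma^{-1}) = \sigma(\gamma)x(w)\sigma(\gamma)^{-1} \quad \mbox{for all $w \in F$.}
\]
Then $\sigma$ is a homomorphism, and on $F$ it is the reduction of $x$ modulo $Z(H)$. Embedding $H/Z(H)$ in a unitary group, we view $\sigma$ as a unitary representation.

Let $\bar{S}$ be the blow-up of $\PP^1 \times \PP^1$ at the points $(p_i,p_i)$. Then $\bar{S} \setminus S$ is a divisor with normal crossings. Its horizontal components correspond to the $r+1$ punctures of $\Sigma_t$. Its vertical components form the fibers over the points $p_i$, and each of these fibers has two components, corresponding to the two pieces in \eqref{e:amalgam}. We make two observations.

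\begin{itemize}
\item[(a)] A meridian of a horizontal component lies in a proper free factor of $F$. So its image under $\sigma$ has finite order.
\item[(b)] Let $D_0$ be a vertical component, with its intersections with the other boundary components removed. The fundamental group of a punctured tubular neighborhood of $D_0$ maps onto a subgroup $\la \mu \ra \times B$ of $\pi_1(S)$, where $\mu$ is a meridian and $B$ is one of the two factors in \eqref{e:amalgam}. Conjugation by $\mu$ acts on $F$ as a Dehn twist: it fixes $B$ pointwise and conjugates the other factor by $g^{\pm 1}$. If $k$ is the order of $x(g)$, then $\mu^k$ fixes $x$, so $\mu^k \in \Pi$ and $\sigma(\mu^k)=1$. Since $x(B)$ is finite, $\sigma$ has finite image on $\Pi \cap (\la \mu \ra \times B)$.
\end{itemize}
These observations also hold for all conjugates of the given elements and subgroups, because the hypothesis on $x$ applies to every proper free factor.

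By Selberg's lemma, there is a finite index subgroup $\Pi' \leqs \Pi$ such that $\sigma(\Pi')$ is torsion-free. Let $S' \to S$ be the corresponding finite cover. Let $T$ be a resolution of the normalization of $\bar{S}$ in $S'$, so $T$ is a smooth projective surface containing $S'$.

The local fundamental group of $S$ at a point of $\bar{S} \setminus S$ is generated by at most two commuting meridians. By (a) and (b), $\sigma$ has finite image on its intersection with $\Pi'$, and so is trivial on this intersection. In particular, $\sigma$ kills every meridian of $T \setminus S'$, and thus $\sigma|_{\Pi'}$ factors through $\pi_1(T)$.

Let $D$ be a connected component of the fiber of $T \to \PP^1$ over $p_1$, and let $D_1$ be an irreducible component of $D$. The fundamental group of the normalization of $D_1$ is generated by loops in any dense Zariski open subset of $D_1$, and such loops can be pushed into $S'$. If $D_1$ maps to a point of $\bar{S}$, then the resulting loops lie in a local fundamental group as in the previous paragraph. Otherwise, $D_1$ dominates a vertical component and they lie in a subgroup as in (b). In both cases they generate a group with finite, and hence trivial, image under $\sigma$. By Theorem \ref{t:LR}, the image of $\pi_1(D)$ is finite.

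Now $D$ has a neighborhood in $T$ that deformation retracts onto $D$. For $t$ close to $p_1$, this neighborhood contains a connected component of the fiber over $t$, and hence a connected finite cover of $\Sigma_t$. So $\sigma$ has finite image on a finite index subgroup of $F$. Therefore the center of $x(F)$ has finite index, and Lemma \ref{l:schur} implies that $x(F)$ is finite.
\end{proof}

\section{Proof of Theorem \ref{t:main1}}\label{s:main}

In Sections \ref{ss:factors} and \ref{ss:tangent}, $Y$ is a closed invariant subset of $X$ and $x$ is a generating point that is generic in $Y$. We abbreviate $H_B(x)$ and $\h_B(x)$ to $H_B$ and $\h_B$. Given a basis $a_1, \ldots, a_r$ of $F$, we set $\h_j = \h_{B_j}$. Our goal is to show that $Y$ contains a neighborhood of $x$ in $X$.

\subsection{Free factors}\label{ss:factors}

The following lemma is the key to the proof.

\begin{lem}\label{l:key}
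If $i,j,l$ are distinct, then $(a_i-1)\h_j = (a_i-1)\h_l$.
\end{lem}

\begin{proof}
Let $u \in (a_i-1)\h_j$. Since $a_i \in B_j$, we have $u \in \h_j$. So $u\partial_j$ is the velocity of a curve in $Y$ by Lemma \ref{l:move}. We apply Lemma \ref{l:rigid}(ii) to the subgroup $B_l$, which contains both $a_i$ and $a_j$. This gives a vector $q \in P = \h_l^\perp$ with
\[
a_iq = q, \qquad a_jq = q+\bar{u}.
\]
The projection onto $P$ commutes with $a_i$, so $\bar{u} \in (a_i-1)P$. Since $q$ is fixed by $a_i$, it follows that $\bar{u}$ is orthogonal to $q$. Therefore
\[
|q|^2 = |a_jq|^2 = |q|^2+|\bar{u}|^2,
\]
and so $\bar{u}=0$. We have shown that $(a_i-1)\h_j \subseteq \h_l$. Now $a_i-1$ is bijective on $(a_i-1)\h_j$, so $(a_i-1)\h_j \subseteq (a_i-1)\h_l$. The result follows by symmetry.
\end{proof}

By Lemma \ref{l:key}, the space $U_i = (a_i-1)\h_j$ does not depend on the choice of $j \ne i$. Note that $U_i \subseteq \h_j$ for all $j \ne i$. Set $U = U_1 + \cdots + U_r$.

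\begin{lem}\label{l:ideal}
The space $U$ is an $H$-invariant ideal of $V$ and $(a_i-1)U = U_i$ for all $i$. Moreover, $U$ is independent of the choice of basis.
\end{lem}

\begin{proof}
Given $i$ and $l$, we can choose $j \notin \{i,l\}$ since $r \geqs 3$. Then
\[
(a_i-1)U_l \subseteq (a_i-1)\h_j = U_i.
\]
As $(a_i-1)U_i=U_i$, we get $(a_i-1)U=U_i$. So $U$ is stable under $F$. Since $x$ is generating, $U$ is stable under $H$ and is therefore an ideal.

Next observe that $[B_j,\h_j] = \sum_{i \ne j}U_i$, which gives
\[
U = [B_2,\h_2]+[B_r,\h_r].
\]
Replacing $a_r$ by $a_1a_r$ changes neither $B_2$ nor $B_r$, so it does not change $U$. The same is clearly true if we permute or invert the $a_i$. These operations connect any two bases.
\end{proof}

\begin{prop}\label{p:large}
For every basis of $F$ and every $j$, we have $[B_j,V] \subseteq \h_j$.
\end{prop}

\begin{proof}
Let $B$ run over the free factors of rank $r-1$, and let $N$ be the subgroup of $H$ generated by the groups $[H_B,H_B^0]$. By Lemmas \ref{l:closed} and \ref{l:ideal}, $N$ is a closed normal subgroup with Lie algebra $U$. Set $K = H/N$, and for any subgroup $A \leqs F$ let $K_A$ be the closure of the image of $A$ in $K$. By construction, $K_B^0$ is central in $K_B$ for each free factor $B$ of rank $r-1$.

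Let $a_1, \ldots, a_r$ be any basis. Then $K_{\la a_1 \ra}^0$ is contained in both $K_{B_2}^0$ and $K_{B_3}^0$. So it is centralized by $B_2$ and $B_3$, which together generate $F$, and thus it lies in $Z(K)$. This shows that every member of a basis of $F$ has finite order in $K/Z(K)$.

It follows from Lemma \ref{l:schur} that each free factor of rank $r-1$ has finite image in $K/Z(K)$. By Theorem \ref{t:main3}, the group $K/Z(K)$ is finite. Hence $F$ acts trivially on $V/U$, which means that $[F,V] \subseteq U$. For $i \ne j$ we conclude that
\[
(a_i-1)V = (a_i-1)[F,V] \subseteq (a_i-1)U = U_i \subseteq \h_j. \qedhere
\]
\end{proof}

We also need to control the fixed space of $F$ on $V$.

\begin{lem}\label{l:center}
For every basis of $F$ and every $j$, we have $V = \h_j+[F,V]$.
\end{lem}

\begin{proof}
We may assume $j=r$. Let $u \in \h_1$. Applying Lemma \ref{l:rigid}(ii) to the cocycle $u\partial_1$ and the subgroup $B_r$, we get $u \in \h_r+(a_1-1)V$. So $\h_1 \subseteq \h_r+[F,V]$.

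In $H/[H,H^0]$ the identity component is central, so the commutator subgroup is finite. By Lemma \ref{l:closed}, it follows that the compact abelian group $H/[H,H]$ has Lie algebra $V/[F,V]$. This group is the product of the images of $H_{B_1}$ and $H_{B_r}$. Therefore $V = \h_1+\h_r+[F,V]$ and the result follows.
\end{proof}

\subsection{Tangent directions}\label{ss:tangent}

Let $\mathcal{D} \subseteq Z^1(F,V)$ be the span of the cocycles $u\partial_j$ with $u \in \h_j$, taken over all $j$ and all bases of $F$.

\begin{prop}\label{p:span}
We have $\mathcal{D} = Z^1(F,V)$.
\end{prop}

\begin{proof}
Fix a basis $a_1, \ldots, a_r$. By symmetry, it suffices to show that $V\partial_r \subseteq \mathcal{D}$. Proposition \ref{p:large} and Lemma \ref{l:center} give
\[
V = \h_r+(a_r-1)V,
\]
so we only need to show that $((a_r-1)v)\partial_r \in \mathcal{D}$ for each $v \in V$.

For $k \geqs 1$, consider the basis $a_1, \ldots, a_{r-1},a_1^ka_r$ and set $u_k = (a_1^ka_r-1)v$. By Proposition \ref{p:large}, $u_k$ lies in $\h_B$ for $B = \la a_2, \ldots, a_{r-1},a_1^ka_r\ra$. So $\mathcal{D}$ contains the cocycle $z_k$ that takes the value $u_k$ on $a_1$ and vanishes on $B$. The equation $z_k(a_1^ka_r)=0$ gives
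\[
z_k(a_r) = -(a_1^{-1}+a_1^{-2}+ \cdots +a_1^{-k})u_k.
\]

Since $H$ is compact, we can let $k \to \infty$ through a sequence with $x(a_1)^k \to 1$. Then $u_k \to (a_r-1)v$. Moreover, $k^{-1}(a_1^{-1}+ \cdots +a_1^{-k})$ converges to the orthogonal projection $\pi_1$ onto the fixed space of $a_1$. Hence
\[
-k^{-1}z_k \to \big(\pi_1(a_r-1)v\big)\partial_r,
\]
and this limit lies in $\mathcal{D}$. Finally, $(1-\pi_1)V = (a_1-1)V \subseteq \h_r$ by Proposition \ref{p:large}. So $\big((1-\pi_1)(a_r-1)v\big)\partial_r$ also lies in $\mathcal{D}$, and we conclude by adding the two cocycles.
\end{proof}

Next we extend these tangent vectors to flows. Fix a basis and an index $j$, and set $L = H_{B_j}$. Choose $\delta>0$, smaller than the injectivity radius of $H$, such that every element of $L$ within distance $\delta$ of $1$ has its logarithm in the Lie algebra of $L$. Since the metric is bi-invariant, each conjugate of $L$ has the same property.

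Let $w \in B_j$ be such that $x(w)$ is within distance $\delta$ of $1$. The corresponding vectors $\log x(w)$ span $\h_j$, since $x(B_j)$ is dense in $L$. For $y \in X$ close to $x$ and $s \in \mathbb{R}$, let $\Phi_s(y)$ be the homomorphism that agrees with $y$ on $B_j$ and satisfies
\begin{equation}\label{e:flow}
\Phi_s(y)(a_j) = \exp(s\log y(w))\,y(a_j).
\end{equation}
This is a smooth local flow whose velocity at $x$ is $(\log x(w))\partial_j$. By the choice of $\delta$, if $y$ is close to $x$ then
\begin{equation}\label{e:log}
\log y(w) \in \h_{B_j}(y) \quad \mbox{whenever $H_{B_j}(y)$ is conjugate to $L$.}
\end{equation}
By Proposition \ref{p:span}, we can choose flows $\Phi^1, \ldots, \Phi^m$ of this form, with $m = \dim X$, whose velocities at $x$ form a basis of $Z^1(F,V)$.

\begin{prop}\label{p:open}
The set $Y$ contains a neighborhood of $x$ in $X$.
\end{prop}

\begin{proof}
Let $\Phi$ be one of the flows above. By \eqref{e:log} and Lemma \ref{l:move}, we have $\Phi_s(y) \in Y$ for all $y \in Y(B_j,L)$ close to $x$. Since $x$ is generic, these points are dense in a neighborhood of $x$ in $Y$. So by continuity, $\Phi_s(y) \in Y$ for all $y \in Y$ close to $x$. It follows that
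\[
(s_1, \ldots, s_m) \mapsto \Phi^1_{s_1} \circ \cdots \circ \Phi^m_{s_m}(x)
\]
maps a neighborhood of $0$ into $Y$. Its derivative at $0$ is invertible, so the inverse function theorem gives the result.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
Set $H = G(x)$, so $x$ is a generating point of $X = H^r$. We may assume $\dim H>0$.

First we note that \emph{every closed invariant subset of $X$ containing a generating point has nonempty interior}. To see this, let $Y'$ be the closure of the Nielsen class of that point. A generic point of $Y'$ is generating by Lemma \ref{l:rigid}(iii), and it is an interior point of $Y'$ by Proposition \ref{p:open}.

Now let $Y$ be the closure of $\N(x)$ and let $\partial Y$ be its boundary in $X$. Then $\partial Y$ is closed and invariant, with empty interior. So it contains no generating point.

Let $\mathcal{C}$ be a component of $X$ that meets $\N(x)$. By Lemma \ref{l:codim}, the closed set $\partial Y \cap \mathcal{C}$ has Hausdorff dimension at most $\dim \mathcal{C}-2$. Therefore $\mathcal{C} \setminus \partial Y$ is connected and dense in $\mathcal{C}$. It is the disjoint union of two open sets, namely its intersections with the interior of $Y$ and with the complement of $Y$. The first of these is nonempty, since it contains $\N(x) \cap \mathcal{C}$. So the second is empty and thus $\mathcal{C} \subseteq Y$.

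The components of $X$ that meet $\N(x)$ are precisely the components of $\Omega(x)$. We conclude that $Y = \Omega(x)$.
\end{proof}

\section{Invariant measures}\label{s:meas}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Let $\mu$ be an ergodic invariant probability measure on $G^r$. The map $y \mapsto G(y)$ is an invariant Borel map to the space of closed subsets of $G$. So it takes a constant value $H$ almost everywhere. Similarly, the Nielsen class of $\bar{y}$ is constant almost everywhere. Hence $\mu$ is concentrated on the generating points in a set $\Omega \subseteq X = H^r$ of the form \eqref{e:Omega}. Let $\lambda$ be the normalized Haar measure on $\Omega$, which is invariant. We must show that $\mu=\lambda$.

\medskip

\noindent \emph{Step 1. Every real algebraic subset of $X$ of dimension less than $\dim X$ is $\mu$-null.}

\medskip

Let $d$ be the least dimension of an algebraic subset of positive measure. Distinct irreducible algebraic sets of dimension $d$ meet in a null set. So for each $\eta>0$, only finitely many of them have measure greater than $\eta$. For small $\eta$, the union of these is a closed invariant set of positive measure. It contains a generating point, so it contains $\Omega$ by Theorem \ref{t:main1}. Hence $d = \dim X$.

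\medskip

\noindent \emph{Step 2. Almost every point is generic in $\Omega$.}

\medskip

Let $\Omega^*$ be the set of points of $\Omega$ at which each function $d_{M,B}$ takes its minimum value on the component containing that point. The complement of $\Omega^*$ is a countable union of algebraic subsets of dimension less than $\dim X$. So $\Omega^*$ is dense in $\Omega$, and $\mu(\Omega^*)=1$ by Step 1.

Let $x \in \Omega^*$, let $B \leqs F$ be finitely generated and set $L = H_B(x)$. Choose an $H$-module $M$ and a vector $v \in M$ with stabilizer $L$. By semicontinuity, $d_{M,B}$ is constant near $x$. So if $y$ is close to $x$, then $y(B)$ fixes a vector close to $v$, and Lemma \ref{l:palais}(iii) shows that $H_B(y)$ is conjugate to a subgroup of $L$. If also $y \in \Omega^*$, then $H_B(y)$ and $L$ have fixed spaces of the same dimension on every $H$-module, so they are conjugate. In particular, $x$ is generic in $\Omega$.

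\medskip

\noindent \emph{Step 3. The measure $\mu$ is a multiple of $\lambda$ on some open set.}

\medskip

Choose a generating point $x \in \Omega^*$ in the support of $\mu$, and let $\Phi^1, \ldots, \Phi^m$ be the flows constructed in Section \ref{ss:tangent}. Let $\Phi$ be one of them, defined by a basis, an index $j$ and a word $w \in B_j$ as in \eqref{e:flow}.

Disintegrate $\mu$ with respect to the map $y \mapsto y|_{B_j}$, using $y(a_j)$ as a coordinate on each fiber. Since $\mu$ is invariant under the automorphisms $a_j \mapsto w'a_j$ with $w' \in B_j$, almost every conditional measure is invariant under left multiplication by $H_{B_j}(y)$. By Step 2 and \eqref{e:log}, we have $\log y(w) \in \h_{B_j}(y)$ for $\mu$-almost all $y$ close to $x$. Hence $\Phi$ preserves $\mu$ near $x$. It also preserves $\lambda$, since it acts on each fiber by a left translation.

Write $\mu = f\lambda$, where $f$ is a distribution. Near $x$, it is annihilated by the vector fields generating $\Phi^1, \ldots, \Phi^m$, and these span the tangent bundle. So $f$ is equal to a constant $\kappa$ near $x$.

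\medskip

\noindent \emph{Step 4. Conclusion.}

\medskip

The set of points of $\Omega$ near which $\mu = \kappa\lambda$ is open, invariant and nonempty. By Theorem \ref{t:main1}, it contains every generating point of $\Omega$. The generating points have full measure for $\mu$, and also for $\lambda$ by Lemma \ref{l:codim}. Therefore $\mu=\lambda$.

Conversely, let $\lambda$ be the normalized Haar measure on some $\Omega(x)$. By Lemma \ref{l:codim}, almost every ergodic component of $\lambda$ is concentrated on the tuples in $\Omega(x)$ that generate $G(x)$. By what we have just proved, each such component is equal to $\lambda$. So $\lambda$ is ergodic.
\end{proof}

\section{Proofs of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:wiegold}]
Here $\Omega(x) = G^r$, so (i) is a special case of Theorem \ref{t:main1}. If $G$ is semisimple, then the pairs that generate a dense subgroup form a nonempty open subset of $G^2$ (see \cite{Fi}). So (ii) follows from (i).
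\end{proof}

\begin{proof}[Proof of Corollary \ref{c:alg}]
The compact group $G = \mathbf{G}(K_v)$ is connected, semisimple and Zariski dense in $\mathbf{G}$. Its closed subgroups are algebraic, so $G(x)=G$. Part (i) now follows from Corollary \ref{c:wiegold}.

In the setting of (ii), the strong approximation theorem of \cite{MVW} states that a finitely generated Zariski dense subgroup of $\mathbf{G}(\Q)$ maps onto $\mathbf{G}(\mathbb{F}_p)$ for all but finitely many $p$. We apply this to the subgroup $\la y_1,y_2\ra$ given by (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hom}]
Let $A$ be the given subgroup, and note that it has finite index in $\Aut(F)$. Choose a $Q$-invariant lattice $\Lambda$ in $W$, let $J = (W \otimes \mathbb{R})/\Lambda$ and set $H = J \rtimes Q$. The homomorphisms $F \to H$ that lift $\pi$ form a component of $H^r$, which we identify with the torus $Z^1(F,J)$.

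Let $E$ be a nonzero $A$-invariant subspace of $H^1(F,W)$ and let $\tilde{E}$ be its preimage in $Z^1(F,W)$. The image of $\tilde{E} \otimes \mathbb{R}$ in $Z^1(F,J)$ is an $A$-invariant subtorus $Y$.

Choose $z \in \tilde{E}$ that is not a coboundary. Since $H^1(Q,W)=0$, the restriction of $z$ to $\ker \pi$ is a nonzero homomorphism. Let $\alpha$ be irrational and let $x \in Y$ be the image of $\alpha z$. Then $x(\ker \pi)$ is infinite. So the identity component of the closure of $x(F)$ is a nontrivial $Q$-invariant subtorus of $J$, and it is equal to $J$ because $W$ is irreducible. Thus $x$ is a generating point of $H^r$.

Finally, $\N(x)$ is contained in finitely many images of $Y$ under $\Aut(F)$. By Theorem \ref{t:main1}, one of these has nonempty interior in $H^r$. Hence $Y = Z^1(F,J)$ and so $E = H^1(F,W)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N. Avni and S. Garion, \emph{Connectivity of the product replacement graph of simple groups of bounded Lie rank}, J. Algebra \textbf{320} (2008), 945--960.

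\bibitem{BPS} M. Boggi, A. Putman and N. Salter, \emph{Generating the homology of covers of surfaces}, Bull. Lond. Math. Soc. \textbf{56} (2024).

\bibitem{Bre} G.E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, New York, 1972.

\bibitem{BGG} T.C. Burness, S. Gerhardt and R.M. Guralnick, \emph{Topological generation of simple algebraic groups}, arXiv:2108.06592.

\bibitem{CDM} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Rigidity of the dynamics of ${\rm Aut}(F_n)$ on representations into a compact group}, arXiv:2603.09456.

\bibitem{CV} T. Cohen and I. Vigdorovich, \emph{On the maximal size of irredundant generating sets in Lie groups and algebraic groups}, arXiv:2603.09640.

\bibitem{DY} Y. Deng and K. Yamanoi, with an appendix joint with L. Katzarkov, \emph{Reductive Shafarevich conjecture}, arXiv:2306.03070.

\bibitem{FH} B. Farb and S. Hensel, \emph{Moving homology classes in finite covers of graphs}, Israel J. Math. \textbf{220} (2017), 605--615.

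\bibitem{Fi} M. Field, \emph{Generating sets for compact semisimple Lie groups}, Proc. Amer. Math. Soc. \textbf{127} (1999), 3361--3365.

\bibitem{Ge1} T. Gelander, \emph{On deformations of $F_n$ in compact Lie groups}, Israel J. Math. \textbf{167} (2008), 15--26.

\bibitem{Ge2} T. Gelander, \emph{${\rm Aut}(F_n)$ actions on representation spaces}, arXiv:2212.11857.

\bibitem{Gil} R. Gilman, \emph{Finite quotients of the automorphism group of a free group}, Canad. J. Math. \textbf{29} (1977), 541--551.

\bibitem{Go} W.M. Goldman, \emph{An ergodic action of the outer automorphism group of a free group}, Geom. Funct. Anal. \textbf{17} (2007), 793--805.

\bibitem{GL} F. Grunewald and A. Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009), 1564--1608.

\bibitem{LR} B. Lasell and M. Ramachandran, \emph{Observations on harmonic maps and singular varieties}, Ann. Sci. \'Ecole Norm. Sup. \textbf{29} (1996), 135--148.

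\bibitem{Lu} A. Lubotzky, \emph{Dynamics of ${\rm Aut}(F_n)$ actions on group presentations and representations}, in Geometry, rigidity, and group actions, 609--643, Univ. Chicago Press, 2011.

\bibitem{MP} J. Malestein and A. Putman, \emph{Simple closed curves, finite covers of surfaces, and power subgroups of ${\rm Out}(F_n)$}, Duke Math. J. \textbf{168} (2019), 2701--2726.

\bibitem{MVW} C.R. Matthews, L.N. Vaserstein and B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. \textbf{48} (1984), 514--532.

\bibitem{Pa} R.S. Palais, \emph{The classification of $G$-spaces}, Mem. Amer. Math. Soc. 36 (1960).

\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

\end{thebibliography}

\end{document}
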